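\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Car}{\mathsf C^{-1}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

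\title[Bundles without potentially strongly semistable reduction]{Semistable vector bundles on $p$-adic curves without potentially strongly semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deninger and Werner asked whether every semistable vector bundle of degree zero on a $p$-adic curve acquires a strongly semistable model on a finite cover. Faltings asked whether it comes from a representation of the fundamental group. For odd $p$, we show that both statements fail on every curve of genus at least two over $\overline{\Q}_p$ after extension of scalars to the spherical completion of $\C_p$, or to any complete algebraically closed field whose residue field is not algebraic over $\F_p$. We give counterexamples of rank two, some of them over discretely valued fields. Over $\overline{\Q}_p$ itself, we construct bundles on a fixed curve with good reduction for which the degree of any Galois cover carrying such a model is divisible by a prescribed integer. The obstruction is a real divisor attached to a Higgs--de Rham flow.
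\end{abstract}
\maketitle

\section{Introduction}

In this paper, we construct semistable vector bundles on $p$-adic curves which have no strongly semistable model on any finite cover. The search for such models goes back to Deninger and Werner \cite{DW05,DW10}. For a curve $X$ over $\overline{\Q}_p$, they attached a continuous representation of the \'etale fundamental group to every bundle of degree zero on $X_{\C_p}$ with \textit{potentially strongly semistable reduction}. This is a $p$-adic counterpart of the theorem of Narasimhan and Seshadri, and Xu \cite{Xu17} showed that it agrees with Faltings' $p$-adic Simpson correspondence \cite{Fal05}. Two questions have guided the subject since. Deninger and Werner asked whether every semistable bundle of degree zero has potentially strongly semistable reduction. Faltings asked whether every semistable Higgs bundle of degree zero comes from a representation. Both questions are usually posed over $\C_p$. The first makes sense over every valued field of mixed characteristic, and the second over every complete algebraically closed one \cite{Heu25}.

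Hahn and Werner \cite{HW} and Hahn \cite{Hahn} approached the first question through Mustafin degenerations, working over a discretely valued field with arbitrary perfect residue field. They obtained models for families of syzygy bundles, including a candidate counterexample of Brenner \cite{Bre}. On the second question, Xu \cite{Xu22} described the image of the correspondence in terms of reductions, and Heuer and Xu \cite{HX} proved that it is open. Xu and Zhu \cite{XZ} showed that any given semistable Higgs bundle of rank two and degree zero with non-zero nilpotent field lies in the image for a suitable lifting of the curve. Bundles with stable but not strongly semistable reduction were considered as a source of counterexamples in Andreatta's preprint \cite{And}. We do not use that work, and we follow \cite{XZ} in regarding the question over $\C_p$ as open.

Our main result, Theorem~\ref{thm-all}, shows that there is no potentially strongly semistable reduction theorem for general fields of mixed characteristic. Let $p$ be odd and let $C$ be a complete algebraically closed extension of $\Q_p$ which is spherically complete, or whose residue field is not algebraic over $\F_p$. Then \textit{every} curve of genus at least two over $\overline{\Q}_p$ carries, over $C$, a stable bundle of degree zero which has no potentially strongly semistable reduction and does not come from a representation. The theorem applies to the spherical completion of $\C_p$, which has the same residue field and the same value group as $\C_p$. A positive answer over $\C_p$ can therefore not rest on these two invariants alone.

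The theorem is deduced from two constructions in rank two. In Theorem~\ref{thm-pencil} we give a pencil of bundles on an explicit curve in $\PP^3_{\Q_p}$. Each member whose parameter has transcendental residue is a counterexample, so the failure already occurs over the discretely valued fields of \cite{Hahn}. In Theorem~\ref{thm-digits} we take a curve with general good reduction and attach a stable bundle $E_A$ to every set $A$ of integers $\ge2$. If $E_A$ has strongly semistable reduction on a Galois cover of degree $d$, then $d\sum_{n\in A}p^{-n}$ is an integer. Sets which are not eventually periodic give counterexamples over spherically complete fields. Eventually periodic sets give bundles over $\overline{\Q}_p$, and show that covers of bounded degree, Galois covers of degree prime to $p$ and Galois covers of $p$-power degree are all insufficient there (Corollary~\ref{cor-degree}). We do not decide the two questions over $\C_p$ itself, and we do not treat $p=2$.

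Our main tool is the obstruction in Theorem~\ref{thm-obs}. A Higgs--de Rham flow which is unstable at every step produces an infinite descending chain of models on finite covers. Any strongly semistable model which maps to the first member of the chain maps to all of them. A degree count then forces the sum $\sum p^{-n}D_n$ of the Hasse divisors of the flow to have finite support and rational coefficients. The flows are a variant of those of Lan, Sheng and Zuo \cite{LSZ19}. The chain is modelled on Langton's elementary modifications \cite{Lan} and on Faltings' construction of crystalline representations \cite{Fal89}. Our examples use the flow on the four-pointed line studied by Sun, Yang and Zuo \cite{SYZ} and Mochizuki's indigenous bundles \cite{Moc96}. To move them to an arbitrary curve, we use the resolution of nonsingularities of Mochizuki and Tsujimura \cite{MT}. That result is applied in a related way in \cite{OAI}.

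\section{Preliminaries}

Throughout, $p$ is an odd prime and $C$ is a complete algebraically closed non-archimedean extension of $\Q_p$, with ring of integers $\oo$, maximal ideal $\mm$ and residue field $k$. We fix an element $t$ of the tilt $\oo^\flat$ with $t^\sharp=-p$, together with its rational powers. Then $\xi=p+[t]$ generates the kernel of $W(\oo^\flat)\to\oo$, and $\oo^\flat/t^c=\oo/p^c$ for $0<c\le1$. Curves over a field are smooth, projective and geometrically connected unless they are called stable.

\subsection{Models and strongly semistable reduction}
A \textit{model} of a curve $Y$ over $C$ is a flat, proper, finitely presented $\oo$-scheme $\cY$ with generic fibre $Y$. Every model is dominated by a semistable one \cite{BL}. We write $\cY/p^a$ for $\cY\otimes\oo/p^a$. A vector bundle on $\cY/p$ lifts to $\cY$, because the obstructions vanish on a curve and formal bundles are algebraic \cite[Ch.~I, \S10]{FK}. The same holds for bundles with trivialised determinant.

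\begin{definition}
A vector bundle on $\cY$, $\cY/p$ or $\cY_k$ is \textit{numerically flat} if its pullback to the normalisation of every component of $\cY_k$ is strongly semistable of degree zero. A bundle $E$ on $Y$ has \textit{strongly semistable reduction} if it extends to a numerically flat bundle on some model. It has \textit{potentially strongly semistable reduction} if this holds after pullback along a finite, possibly ramified, cover of curves.
\end{definition}

Numerical flatness is preserved by pullback. In particular, on any curve mapping to $\cY_k$, the line bundle quotients of a numerically flat bundle have non-negative degree.

We say that $E$ \textit{comes from a representation} if $E\otimes\widehat\Oh\cong\rho\otimes\widehat\Oh$ on the pro-\'etale site of $Y$ for some continuous $\rho\colon\pi_1(Y)\to\mathrm{GL}_r(C)$. This means that $(E,0)$ corresponds to $\rho$ under the $p$-adic Simpson correspondence \cite{Fal05,Heu25}. We only use that $E$ then becomes trivial on the universal pro-finite-\'etale cover of $Y$.

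\begin{lemma}\label{lem-basic}
Let $\cY$ be a semistable model.
\begin{enumerate}
\item A non-zero section of a vector bundle $\cV$ on $\cY/p^a$ can be written as $cs$, where $c\in\oo$, $|c|>|p^a|$, and $s$ is a section of $\cV/(p^a/c)$ which is non-zero on $\cY_k$.
\item Let $s\colon\cM\to\cV$ be a map of vector bundles on $\cY_k$, with $\cM$ numerically flat. Suppose that $s$ vanishes on a non-empty set of components, and that $\cV$ is semistable of degree zero on the normalisations of all other components. Then $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sections of $\cV$ over an affine open form a free $\oo/p^a$-module, since this module descends to a flat module over an Artinian local subring. For (1), take a finite affine cover and let $c$ be a coordinate of the section of largest absolute value. For (2), recall that a map between semistable bundles of degree zero has constant rank. Hence the vanishing of $s$ passes from a component to all adjacent ones. The claim follows because $\cY_k$ is connected and reduced.
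\end{proof}

\subsection{Higgs--de Rham flows}\label{sec-flows}
Let $\cZ$ be a smooth model of a curve and let $\cD\subset\cZ$ be a disjoint union of sections. We need two cases: either $\cZ$ has genus at least two and $\cD=\emptyset$, or $\cZ=\PP^1$ and $\cD=\{0,1,-1,\infty\}$.

Fix a smooth projective lifting of $(\cZ,\cD)/p^2$ along $W_2(\oo^\flat)\to\oo/p^2$. Cover it by finitely many affine opens $U_i$ with \'etale coordinates $T_i$. In the second case we use the obvious lifting, with coordinate $x$. For $i\in\{0,1,-1,\infty\}$ we then let $U_i$ be the complement of the other three points, with $T_i=x-i$ for $i\ne\infty$ and $T_\infty=1/x$. In both cases, $U_i\cap U_j$ does not meet $\cD$ for $i\neq j$. Let $F_i$ be the Frobenius lift on $U_i$ which is compatible with the Witt vector Frobenius $\varphi$ and satisfies $F_i^*T_i=T_i^p$.

Let $Z^\flat$ be the reduction of the lifting modulo $p$, and put $Z_c=Z^\flat\otimes\oo^\flat/t^c$. Thus $Z_1=\cZ/p$. We denote the special fibre by $Z_k$ and the sheaf of relative differentials with simple poles along $\cD$ by $\omega$. The absolute Frobenius induces a map $F\colon Z_p\to Z_1$.

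From now on, a \textit{Higgs bundle} is a rank two bundle $G$ on $Z_1$ with a linear map $\theta\colon G\to G\otimes\omega$ of square zero. Its \textit{inverse Cartier transform} $\Car(G)$ is the following bundle with connection on $Z_p$. On $U_i$ it is $F^*G$ with the connection $\nabla_i$, and chart $j$ is glued to chart $i$ by $g_{ij}$, where
\begin{equation}\label{eq-cartier}
\nabla_i=\nabla^{\mathrm{can}}+\frac{dF_i}{p}(F^*\theta),\qquad
g_{ij}=1+\Big\langle\frac{F_j^*-F_i^*}{p},F^*\theta\Big\rangle .
\end{equation}
Modulo $\mm$ and up to a sign, this is the functor of Ogus and Vologodsky \cite{OV} in the form given in \cite{LSZ15}. Its $p$-curvature is $-F^*\theta$.

Let $H=\Car(G)$ and let $L\subset H/tH$ be a line subbundle with quotient $Q$. Let $\Fil\subset H$ be the preimage of $L$. Then $G'=\Fil/t\Fil$ is a vector bundle on $Z_1$, with an exact sequence
\[
0\to Q\xrightarrow{\ t\ }G'\to L\to0 .
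\]
The operator $t\nabla$ induces a Higgs field on $G'$. It is the composite $G'\to L\to Q\otimes\omega\to G'\otimes\omega$, whose middle arrow is the second fundamental form of $L$. We call $G'$ a \textit{successor} of $G$. Tensoring $G$ with a line bundle only tensors $H$ and $G'$ with line bundles.

\begin{definition}
An \textit{unstable flow} is a sequence of Higgs bundles $G_0,G_1,\dots$, in which $G_n$ is the successor of $G_{n-1}$ defined by a subbundle $L_n$ with quotient $Q_n$, such that $\ell=\frac12(\deg L_n-\deg Q_n)$ is positive and independent of $n\ge1$.
\end{definition}

For $n\ge2$, the bundle $H_n=\Car(G_{n-1})$ is an extension of $F^*L_{n-1}$ by $F^*Q_{n-1}$. Since $\deg L_n>\deg F^*Q_{n-1}$, the induced map
\[
h_n\colon L_n\to F^*L_{n-1}
\]
on $Z_k$ is non-zero. Its divisor $D_n$, the \textit{Hasse divisor}, has degree $(p-1)\ell$. We set
\[
\Delta=\sum_{n\ge2}p^{-n}D_n .
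\]
This is a possibly infinite sum of points of $Z_k$ with non-negative real coefficients, of total degree $\ell/p$. We call $\Delta$ \textit{rational} if it has finite support and rational coefficients.

\subsection{Indigenous bundles}\label{sec-indig}
Assume that $Z_k$ has genus $g\geq2$, and let $\cT=\omega^{-1}$. An \textit{indigenous bundle} on $Z_k$ is the projectivisation of a rank two bundle with connection $H$ which has a line subbundle $L$ whose second fundamental form is an isomorphism. Then $\Hom(L,H/L)=\cT$, and one can choose $H$ with trivial determinant. On a stable pointed curve one uses logarithmic connections with nilpotent residues at the marked points. We need the following results of Mochizuki.

\begin{enumerate}
\item[(M1)] The indigenous bundles on a stable $r$-pointed curve of genus $g$ form an affine space of dimension $3g-3+r$. The determinant of the $p$-curvature is the Frobenius pullback of a quadratic differential with at most simple poles at the marked points. Its vanishing defines the locus of \textit{nilpotent} indigenous bundles, which is finite and flat of degree $p^{3g-3+r}$ over $\overline{\cM}_{g,r}\otimes\F_p$ \cite[I.2.9, II.2.3]{Moc96}.
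\item[(M2)] A nilpotent indigenous bundle on $Z_k$ is a reduced point of its fibre if and only if it is \textit{ordinary}. This means that the map
\[
H^1(\cT)\xrightarrow{F^*}H^1(F^*\cT)\to H^1(\cT)
\]
is bijective, where the second arrow is induced by the $p$-curvature and by $\End H\to\Hom(L,H/L)$. In this case the $p$-curvature vanishes nowhere \cite[II.2.12, II.2.13, II.3.2]{Moc96}.
\item[(M3)] For a nilpotent ordinary indigenous bundle, the divisor along which $L$ meets the kernel of the $p$-curvature is reduced, and it determines the indigenous bundle \cite[II.2.6]{Moc96}.
\item[(M4)] A general curve carries a \textit{dormant ordinary} indigenous bundle. This is one of the form $H=(F^*E_k,\nabla^{\mathrm{can}})$, with $\det E_k$ trivial, for which
\[
H^1(\End^0E_k)\xrightarrow{F^*}H^1(\End^0H)\to H^1(\cT)
\]
is bijective. See \cite[II.2.8]{Moc99} and \cite[Theorem 3.3]{Wak}.
\end{enumerate}

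The bundle $E_k$ in (M4) is stable. Indeed, a line subbundle of non-negative degree would pull back to $L$, which is not horizontal.

For $e\in H^1(Z_1,\cT)$, let $G(e)$ be the extension of $\Oh$ by $\cT$ with class $e$, with the Higgs field $G(e)\to\Oh=\cT\otimes\omega\subset G(e)\otimes\omega$. We use the same notation on $Z_k$. By \cite[Theorem 2.8]{OV}, a rank two connection on $Z_k$ with nilpotent $p$-curvature is an inverse Cartier transform. If the $p$-curvature vanishes nowhere, neither does the Higgs field. Hence every nilpotent ordinary indigenous bundle is the projectivisation of $\Car(G(a))$ for some $a\in H^1(Z_k,\cT)$. The divisor in (M3) is then the Hasse divisor.

\section{The main obstruction}

In this section we attach vector bundles in characteristic zero to an unstable flow, and we show that $\Delta$ obstructs their strongly semistable reduction.

\subsection{Formal set-up}
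Let $\cY$ be a model of a curve $Y$, and let $\cY^+$ be its normalisation in an algebraic closure of $C(Y)$. It is the inverse limit of models of finite covers of $Y$ which are finite over $\cY$. Let $\operatorname{Spec}R^+$ be the preimage of an affine open of $\cY$. The ring $R^+$ is normal and closed under taking $p$-th roots, so Frobenius $R^+/p^{1/p}\to R^+/p$ is bijective. Hence the $p$-adic completion of $R^+$ is perfectoid, and it equals $W(R^\flat)/\xi$, where $R^\flat$ is its tilt \cite[\S3]{BMS}.

The schemes $\operatorname{Spec}R^\flat/t^c$ glue to a scheme $S_c$, which is flat over $\oo^\flat/t^c$. We have $S_c=\cY^+/p^c$ for $c\le1$, and Frobenius gives isomorphisms $\varphi\colon S_{pc}\to S_c$.

\begin{definition}
An \textit{adapted map} is an $\oo$-morphism $q\colon\cY/p^2\to\cZ/p^2$ which is non-constant on $\cY_k$, together with a $p$-th root $u_i$ of $q^*T_i$ on the preimage of $U_i$ in $\cY^+/p^2$, for each $i$.
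\end{definition}

For example, the reduction of any dominant map $\cY\to\cZ$ admits such roots. We also write $q$ for the induced map $S_1\to Z_1$. Over $U_i$, it extends uniquely to an $\oo^\flat$-morphism $\pi_i\colon S_p\to Z_p$ with $\pi_i^*T_i=\varphi^*u_i$. The derivations
\[
a_{ij}=(\pi_j^*-\pi_i^*)/t \pmod t
\]
form a cocycle. For a Higgs bundle $G$, let $q^\circ G$ be the bundle on $S_1$ obtained from $q^*G$ by regluing chart $j$ to chart $i$ with $1+\langle a_{ij},\theta\rangle$. This is a version of the twisted pullback of \cite{Fal05}. If $\theta=0$, it is the usual pullback.

\begin{definition}
A vector bundle $\cE$ on $\cY$ \textit{realises} an unstable flow $(G_n)$ along $q$ if its pullback to $S_1$ is isomorphic to $q^\circ G_0\otimes N$, for a line bundle $N$ with $N^{-2}\cong q^*\det G_0$.
\end{definition}

\begin{theorem}\label{thm-obs}
Let $\cE$ realise an unstable flow along an adapted map $q$, and let $E$ be its generic fibre. Let $f\colon Y'\to Y$ be a finite cover, and let $M\to f^*E$ be a non-zero map from a vector bundle $M$ on $Y'$.
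\begin{enumerate}
\item If $M$ has potentially strongly semistable reduction, or if $M$ comes from a representation, then $\Delta$ is rational.
\item Suppose that $\cY=\cZ$, that $q$ is the identity and that $f$ is Galois of degree $d$. If $M$ has strongly semistable reduction, then $d\Delta$ has integer coefficients.
\end{enumerate}
\end{theorem}

We give the proof in Subsection~\ref{sec-proofobs}.

\begin{corollary}\label{cor-obs}
If $\Delta$ is not rational, then $E$ is semistable of degree zero, has no potentially strongly semistable reduction, and does not come from a representation.
\end{corollary}

\begin{proof}
The degree is zero by the choice of $N$. A line subbundle of positive degree would acquire a non-zero section on a finite cover, which contradicts the theorem for $M=\Oh$. For the remaining claims take $M=E$.
\end{proof}

\subsection{Technical lemmata}
Let $H$ be a bundle with connection on $Z_p$. The maps $\pi_i$ agree modulo $t$, and $t^p=0$. Hence the bundles $\pi_i^*H$ glue to a bundle $H_S$ on $S_p$ by the Taylor isomorphisms
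\begin{equation}\label{eq-taylor}
\pi_j^*s\longmapsto\sum_{m=0}^{p-1}\frac{(\pi_j^*T-\pi_i^*T)^m}{m!}\,\pi_i^*\big(\nabla_{d/dT}^ms\big).
\end{equation}
These do not depend on the local coordinate $T$. Note that $\nabla$ has no poles on the overlaps, and that $H_S/t=q^*H$.

\begin{lemma}\label{lem-key}
Let $G$ be a Higgs bundle and $H=\Car(G)$.
\begin{enumerate}
\item The identifications $\pi_i^*F^*G=\varphi^*q^*G$ glue to an isomorphism $H_S\cong\varphi^*(q^\circ G)$.
\item Let $G'$ be the successor defined by $L\subset H/tH$, and let $\Fil_S\subset H_S$ be the preimage of $q^*L$. Then $\Fil_S/t\Fil_S\cong q^\circ G'$, compatibly with the projections to $q^*L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We compare the transition maps on an affine open $\operatorname{Spec}R^+/p$ over $U_i\cap U_j$. Lift $u_i$ to $R^+$ and choose compatible $p$-power roots of the lift. This gives $\tau_i\in R^\flat$ with $\tau_i^\sharp\equiv q^*T_i$ modulo $p^2$ and $\tau_i\equiv\varphi^*u_i$ modulo $t^p$. Since $T_i$ is \'etale and $W_2(R^\flat)/\xi=R^+/p^2$, the map $q^*$ lifts uniquely to a $W_2(\oo^\flat)$-algebra map
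\[
\psi_i\colon\Oh(U_i\cap U_j)\to W_2(R^\flat),\qquad\psi_i(T_i)=[\tau_i].
\]
It reduces to $\pi_i^*$. We have $\varphi\psi_i=\psi_iF_i^*$, because both sides agree modulo $p$ and on $T_i$. Define $\psi_j$ in the same way.

Put $T=T_j$, $x=\psi_i(T)$ and $y=\psi_j(T)$. Then $\varphi(y)=y^p$ and $y-x=\xi w$, where $w\equiv a_{ij}(T)$ modulo $(p,t)$. Let $\Theta=F^*\langle d/dT,\theta\rangle$. For a section $s$ pulled back by $F$, formula \eqref{eq-cartier} gives $\nabla_js=T^{p-1}\Theta s\,dT$. The transition map of $H_S$ is \eqref{eq-taylor} for $\nabla_j$, followed by $\pi_i^*g_{ij}$. As $\Theta^2=0$, it equals $1+\kappa\Theta$, where
\[
\kappa=\sum_{m=1}^{p-1}\frac1p\binom pm x^{p-m}(y-x)^m+\frac{x^p-\varphi(x)}p \pmod{(p,t^p)}.
\]
In $W_2(R^\flat)$ we have $\xi^p=[t]^p$ and $\varphi(\xi)=p+[t]^p$. Therefore $p$ times the right hand side is
\[
y^p-(y-x)^p-\varphi(x)=\varphi(\xi w)-(\xi w)^p=p\,\varphi(w)+[t]^p\big(\varphi(w)-w^p\big).
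\]
The last bracket is divisible by $p$, and $W_2(R^\flat)$ is flat over $\Z/p^2$. Hence $\kappa\equiv w^p$ modulo $(p,t^p)$. So $1+\kappa\Theta=\varphi^*(1+\langle a_{ij},\theta\rangle)$, as required.

(2) Over $U_i$, pullback by $\pi_i$ identifies $q^*G'$ with $\Fil_S/t\Fil_S$. For a section $s$ of $\Fil$, the right hand side of \eqref{eq-taylor} is congruent to $\pi_i^*s+a_{ij}(T)\,\pi_i^*(t\nabla_{d/dT}s)$ modulo $t^2H_S\subset t\Fil_S$. This is the transition map of $q^\circ G'$.
\end{proof}

For a bundle or a map $V$ on $Z_1$, let $V^{(n)}$ be the transport of $q^*V$ to $S_{1/p^n}$ along the isomorphism $\varphi^n\colon S_1\to S_{1/p^n}$. We use the same notation modulo $\mm$. For line bundles and their maps, the $p^n$-th tensor power of $V^{(n)}$ is the restriction of $q^*V$.

\begin{lemma}\label{lem-chain}
Let $\cE$ realise an unstable flow, and let $\Lambda_0$ be its pullback to $\cY^+$. There are vector bundles $\Lambda_0\supset\Lambda_1\supset\cdots$ on $\cY^+$ with the following properties.
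\begin{enumerate}
\item We have $\Lambda_{n-1}/\Lambda_n\cong Q_n^{(n)}\otimes N$ and $p\Lambda_0\subset\mm\Lambda_n$.
\item Modulo $\mm$, the map $\Lambda_n\to\Lambda_0$ factors as
\[
\Lambda_n\twoheadrightarrow L_n^{(n)}\otimes N\xrightarrow{h_n^{(n)}}L_{n-1}^{(n-1)}\otimes N\to\cdots\xrightarrow{h_2^{(2)}}L_1^{(1)}\otimes N\hookrightarrow\Lambda_0,
\]
where the last arrow is the inclusion of a subbundle.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the twist by $N$ from the notation. We construct $\Lambda_n$ inductively, together with an isomorphism
\[
(\varphi^n)^*\big(\Lambda_n/p^{1/p^n}\big)\cong q^\circ G_n .
\]
For $n=0$ this is given. Assume it for $n-1$. By Lemma~\ref{lem-key}(1), pullback by $\varphi^n\colon S_p\to S_{1/p^{n-1}}$ identifies $\Lambda_{n-1}/p^{1/p^{n-1}}$ with $(H_n)_S$. Let $\Lambda_n\subset\Lambda_{n-1}$ be the preimage of $\Fil_S$. It is the kernel of a surjection onto the line bundle $Q_n^{(n)}$ on the Cartier divisor $S_{1/p^n}$, so it is locally free. Since $p^{1/p^{n-1}}\Lambda_{n-1}\subset p^{1/p^n}\Lambda_n$, the same pullback identifies $\Lambda_n/p^{1/p^n}$ with $\Fil_S/t\Fil_S$. By Lemma~\ref{lem-key}(2), this completes the induction. As $\sum_{n\geq1}p^{-n}<1$, we obtain (1).

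Modulo $\mm$, the bundle $\Lambda_{n-1}$ is $H_n^{(n)}$, and the image of $\Lambda_n$ in it is $L_n^{(n)}$. The surjection $\Lambda_{n-1}\to L_{n-1}^{(n-1)}$ is induced by $G_{n-1}\to L_{n-1}$. Under Lemma~\ref{lem-key}(1) it corresponds to $H_n\to F^*L_{n-1}$. Its restriction to $L_n^{(n)}$ is therefore $h_n^{(n)}$, which proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm-obs}}\label{sec-proofobs}
We first find a semistable model $\cY'\to\cY$ of a finite cover of $Y$, a numerically flat bundle $\cM$ on $\cY'/p$, and a map
\[
s\colon\cM\to\cE|_{\cY'/p}
\]
which is non-zero on $\cY'_k$.

Suppose that $M$ has potentially strongly semistable reduction. In (1) we may enlarge $Y'$, so in both parts we may assume that $M$ has strongly semistable reduction. Choose a numerically flat extension of $M$ to a semistable model $\cY'$ of $Y'$ which maps to $\cY$. A multiple of $M\to f^*E$ extends to $\cY'$ and is non-zero modulo some $p^a$. We obtain $s$ by applying Lemma~\ref{lem-basic}(1) to its reduction modulo $p^{a+1}$.

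Suppose instead that $M$ comes from a representation. The generic fibre of the $p$-adic completion of $\cY^+$ is a perfectoid space. It surjects onto $Y'$ and maps to the universal pro-finite-\'etale cover of $Y'$. So $M$ is trivial on it, and $E$ has a non-zero section there. After scaling, this is a section of the $p$-adic completion of $\Lambda_0$, and it is non-zero modulo some $p^a$. Its reduction modulo $p^{a+1}$ is defined on a finite cover of $\cY$. We pull it back to a semistable model $\cY'$ dominating this cover. It stays non-zero modulo $p^a$, because the functions on $\cY'$ over an affine open of $\cY$ lie in the corresponding ring $R^+$. Lemma~\ref{lem-basic}(1) again gives $s$, now with $\cM=\Oh$.

On a component of $\cY'_k$ which $q$ contracts, $\cE$ is semistable of degree zero. Indeed, such a component lies over a single chart, so $\cE$ becomes $N^{\oplus2}$ on a finite cover of it, and $N$ has degree zero there. By Lemma~\ref{lem-basic}(2), the map $s$ is non-zero on some component which dominates $Z_k$. Let $\Gamma$ be its normalisation, let $\gamma\colon\Gamma\to Z_k$ be the induced map, and let $B$ be the divisor of zeros of $s|_\Gamma$. We claim that
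\begin{equation}\label{eq-B}
B=\gamma^*\Delta .
\end{equation}

Fix $n\ge2$. The bundles $N,\Lambda_1,\dots,\Lambda_n$ and the maps of Lemma~\ref{lem-chain} descend to a finite cover of $\cY$. Pull them back to a semistable model $\cY''$ which dominates both this cover and $\cY'$.

We show by induction on $j\le n$ that $s$ takes values in $\Lambda_j/p\Lambda_0$. Assume this for $j-1$, and suppose that the induced map $\cM\to\Lambda_{j-1}/\Lambda_j$ is non-zero. Lemma~\ref{lem-basic}(1) then gives a non-zero map
\[
\cM\to Q_j^{(j)}\otimes N
\]
on $\cY''_k$. Since $\deg H_j=p^j\deg G_0$, the target has degree $-m\ell/p^j$ on a component of degree $m\geq0$ over $Z_k$. So the map vanishes on all components with $m>0$. It is then zero by Lemma~\ref{lem-basic}(2), a contradiction.

Thus, modulo $\mm$, the map $s$ factors through $\Lambda_n$. We apply Lemma~\ref{lem-chain}(2) on a component of $\cY''_k$ above $\Gamma$ and find
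\[
B\ \ge\ \gamma^*\sum_{j=2}^np^{-j}D_j .
\]
On that component, the image of $s$ is the line bundle $(L_1^{(1)}\otimes N)(-B)$. It is a quotient of $\cM$, so its degree is non-negative. This gives
\[
\deg B\le\deg(\gamma)\,\ell/p=\deg\gamma^*\Delta .
\]
The curve $\Gamma$ and the divisor $B$ do not depend on $n$. Letting $n\to\infty$, we obtain \eqref{eq-B}.

Consequently $\deg(\gamma)\Delta=\gamma_*B$ is a divisor with finite support and integer coefficients. This proves (1). In the situation of (2), $\deg(\gamma)$ is the residue degree of a valuation in the Galois extension $C(Y')/C(Y)$. Hence it divides $d$. \qed

\section{Vector bundles without strongly semistable models}

We can now state our main theorem.

\begin{theorem}\label{thm-all}
Assume that $k$ is not algebraic over $\F_p$, or that $C$ is spherically complete. Let $X$ be a curve of genus at least two over $\overline{\Q}_p$. Then $X_C$ carries a stable vector bundle of degree zero which has no potentially strongly semistable reduction and does not come from a representation.
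\end{theorem}

It rests on the following two results in rank two.

\begin{theorem}\label{thm-pencil}
Let $Y\subset\PP^3_{\Q_p}$ be the curve
\[
y_2^{2p}=y_0^{2p}-y_1^{2p},\qquad y_3^{2p}=y_0^{2p}+y_1^{2p}.
\]
There are classes $\eta_0,\eta_1\in H^1(Y,\Oh(-2p))$ with the following property. Let $K$ be a complete valued extension of $\Q_p$, and let $z\in\Oh_K$ have residue transcendental over $\F_p$. Then the extension
\[
0\to\Oh(-p)\to E_z\to\Oh(p)\to0
\]
on $Y_K$ with class $\eta_1-z\eta_0$ is semistable of degree zero. Over any $C\supset K$, it has no potentially strongly semistable reduction and does not come from a representation.
\end{theorem}

\begin{theorem}\label{thm-digits}
For every $g\ge2$ there is a dense open substack $\mathcal U_g\subset\cM_g\otimes\F_p$ with the following property. Let $Z$ be a curve over $C$ with good reduction in $\mathcal U_g$, and let $A\subset\Z_{\ge2}$. Assume that $C$ is spherically complete or that $A$ is eventually periodic. Then there is a stable bundle $E_A$ on $Z$ of rank two with trivial determinant such that:
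\begin{enumerate}
\item If $E_A$ has strongly semistable reduction on a Galois cover of degree $d$, then $d\sum_{n\in A}p^{-n}\in\Z$.
\item If $A$ is not eventually periodic, then $E_A$ has no potentially strongly semistable reduction and does not come from a representation.
\end{enumerate}
If $Z$ is defined over $\overline{\Q}_p$ and $A$ is eventually periodic, then $E_A$ can be chosen over $\overline{\Q}_p$.
\end{theorem}

\begin{corollary}\label{cor-degree}
Let $Z$ be a curve over $\overline{\Q}_p$ with good reduction in $\mathcal U_g$, and let $d_0\ge1$. There is a stable rank two bundle $E$ on $Z$ with trivial determinant such that $d_0$ divides the degree of every Galois cover on which $E$ has strongly semistable reduction.
\end{corollary}

\begin{proof}
Choose $m,r\ge1$ such that $d_0$ divides $p^m(p^r-1)$. For $A=\{m+rj\mid j\ge1\}$, the sum $\sum_{n\in A}p^{-n}$ is the inverse of $p^m(p^r-1)$.
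\end{proof}

\begin{remark}
Let $C$ be the spherical completion of $\C_p$ and let $Z$ have good reduction. Since $k=\overline{\F}_p$, every point of the Jacobian of $Z$ is topologically torsion. So every line bundle of degree zero comes from a representation \cite{Heu24}, and the failure in Theorem~\ref{thm-digits} begins in rank two. By Theorem~\ref{thm-obs}, adding a trivial bundle to $E_z$ or to a bundle in Theorem~\ref{thm-digits}(2) gives semistable counterexamples of every higher rank.
\end{remark}

\subsection{Proof of Theorem~\ref{thm-pencil}}\label{sec-pencil}
Let $\cZ=\PP^1$ and $\cD=\{0,1,-1,\infty\}$, so that $\omega\cong\Oh(2)$. For $w\in\PP^1(\oo/p)$, let $G[w]$ be the bundle $\Oh(1)\oplus\Oh$ with a Higgs field $\Oh(1)\to\omega$ whose divisor is $w$. The self-map of $\PP^1$ in the next proof was introduced in \cite{SYZ}. It is a Latt\`es map \cite{LSW}, but we only need its degree.

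\begin{lemma}\label{lem-line}
For every $z\in\oo$, there is an unstable flow with $G_0=G[z]$. If the residue of $z$ is transcendental over $\F_p$, then $\Delta$ has infinite support.
\end{lemma}

\begin{proof}
On $Z_k$, the bundle $\Car(G[w])$ has odd degree $p$. So it has a line subbundle $L$ of degree greater than $p/2$. If $L$ were horizontal, it would equal the kernel $F^*\Oh$ of the $p$-curvature, which has degree zero. Hence the second fundamental form is non-zero. This gives $2\deg L-p\le2$, so $\deg L=(p+1)/2$. Because $H^1(\Oh(-1))=0$, the subbundle $L$ lifts to $Z_1$ and the extension defining the successor splits. The successor is therefore a twist of some $G[w']$. Iterating, we obtain an unstable flow with $\ell=1/2$.

We now let $w$ vary. On $\PP^1\times\PP^1$ over $\F_p$, the bundles $G[w]$ form the family $\Oh(1,0)\oplus\Oh(0,1)$, with the Higgs field vanishing on the diagonal. Apply \eqref{eq-cartier} with the absolute Frobenius of this surface. We obtain an extension of $\Oh(p,0)$ by $\Oh(0,p)$, whose second Chern number is $p^2$. Its splitting type does not depend on $w$. So it has a subbundle $\Oh(\frac{p+1}2,-b)$ with quotient $\Oh(\frac{p-1}2,p+b)$. Comparing second Chern numbers gives $b=p(p-1)/2$.

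The second fundamental form is thus a section of $\Oh(1,p^2)$ which is non-zero for every $w$. Its divisor is the graph of the map $w\mapsto w'$. This map is therefore defined over $\F_p$ and has degree $p^2$. If the residue $z_0$ of $z$ is transcendental, its iterates $z_0,z_1,\dots$ are pairwise distinct.

The map from the subbundle to $\Oh(p,0)$ is a section of $\Oh(\frac{p-1}2,b)$, and it is also non-zero for every $w$. The fibre of its divisor over $w=z_{n-1}$ is $D_n$. Since $b>0$ and no component has constant $w$, some component of this divisor is finite over both factors. Its points over $z_1,z_2,\dots$ have infinitely many different first coordinates. All of these lie in the support of $\Delta$.
\end{proof}

Let $\cY\subset\PP^3_{\Z_p}$ be defined by the equations of $Y$. It is finite and flat over $\PP^1$ through the map $q$ given by $x=(y_0/y_1)^{2p}$. We make $q$ adapted by choosing
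\[
u_0=(y_0/y_1)^2,\qquad u_1=(y_2/y_1)^2,\qquad u_{-1}=(y_3/y_1)^2,\qquad u_\infty=(y_1/y_0)^2 .
\]
Put $v_i=i+u_i$ for $i\ne\infty$ and $v_\infty=1/u_\infty$. On the overlaps we have $v_i^p\equiv x$ modulo $p$ and $\pi_i^*x=\varphi^*v_i$. Since $t^\sharp=-p$, this gives
\begin{equation}\label{eq-cocycle}
a_{ij}(x)=-(v_j-v_i)^p/p\pmod p .
\end{equation}
So the cocycle $a_{ij}$ is already defined on $\cY\otimes\F_p$.

We identify $\Oh(1)$ on $\PP^1$ with $\Oh(\infty)$ and write the Higgs field of $G[z]$ as $(x-z)\,dx/(x^3-x)$. For $m=0,1$, the cocycle $x^ma_{ij}(x)/(x^3-x)$ defines a class in $H^1(\cY\otimes\F_p,\Oh(-2p))$. Lift it to a class $\eta_m\in H^1(\cY,\Oh(-2p))$. The extension of $\Oh(p)$ by $\Oh(-p)$ on $\cY_\oo$ with class $\eta_1-z\eta_0$ then reduces to $q^\circ G[z]\otimes\Oh(-p)$ on $S_1$. Hence it realises the flow of Lemma~\ref{lem-line}, and Corollary~\ref{cor-obs} applies. \qed

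\subsection{Proof of Theorem~\ref{thm-digits}}\label{sec-digits}
We build a flow which passes through two fixed indigenous bundles in the order prescribed by $A$. We first check that there are two to choose from.

\begin{lemma}\label{lem-two}
A general curve of genus $g\geq2$ in characteristic $p$ has at least two nilpotent ordinary indigenous bundles.
\end{lemma}

\begin{proof}
If a logarithmic connection has a residue with eigenvalues $\pm\sigma$, then the determinant of its $p$-curvature at that point is $-(\sigma^p-\sigma)^2$. As a polynomial in $\sigma^2$, this has a simple zero at $0$, and all its other zeros are double.

The indigenous bundles on $(\PP^1;\lambda_1,\lambda_2,\lambda_3,\infty)$ are given by the equations
\[
(fy')'+(x-\beta)y=0,\qquad f=\prod_i(x-\lambda_i).
\]
By (M1), the traceless part of the $p$-curvature at $d/dx$ has determinant $\Pi/f^p$, for a polynomial $\Pi(\beta;\lambda_1,\lambda_2,\lambda_3)$ over $\F_p$. Affine changes of $x$ show that $\Pi$ is homogeneous of degree $p$ and invariant under simultaneous translation of its arguments. It is also symmetric in the $\lambda_i$. For $(\lambda_i)=(0,0,1)$, the exponents at $x=0$ are $-\frac12\pm\sigma$, with $\sigma^2=\frac14-\beta$. Hence $\Pi(\beta;0,0,1)=\pm(\sigma^p-\sigma)^2$. So $\pm\Pi$ is monic of degree $p$ in $\beta$, and $\frac14$ is the only simple root of $\Pi(\beta;0,0,1)$.

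By Hensel's lemma and these symmetries, $\Pi(\beta;0,1,\lambda)$ has a simple root with $\beta=\frac14$ at $\lambda=0$, one with $\beta=\frac34$ at $\lambda=1$, and one with $\beta/\lambda=\frac14$ at $\lambda=\infty$. Suppose that it had only one simple root in an algebraic closure of $\F_p(\lambda)$. This root would be separable and Galois invariant, so it would lie in $\F_p(\lambda)$. Being integral, it would be a polynomial. The conditions at $0$ and $\infty$ force it to be $(1+\lambda)/4$, which contradicts the condition at $1$. So a general four-pointed line has two nilpotent indigenous bundles which are reduced points.

Glue such a line and $2g-4$ three-pointed lines to a stable curve of genus $g$. By the first paragraph, the equations $\sigma^2=0$ at all nodes define an open subscheme of its scheme of nilpotent indigenous bundles. Indigenous bundles satisfying these equations are the same as tuples of indigenous bundles on the pointed components \cite[Ch.~I, \S2]{Moc96}. A three-pointed line has exactly one, and it is nilpotent. Hence our stable curve has two reduced points in its fibre. By the flatness in (M1), so does a general smooth curve. We conclude by (M2).
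\end{proof}

Let $\mathcal U_g$ be a dense open substack on which Lemma~\ref{lem-two} and (M4) hold. Let $\cZ$ be the smooth model of $Z$. Put $V=H^1(Z^\flat,\cT)$, which is a free $\oo^\flat$-module of rank $3g-3$. For $e\in V$ we write $G(e)$ for $G(e\bmod t)$.

Suppose that $\Car(G)$ is indigenous modulo $\mm$ and that its subbundle $L$ lifts to $Z_1$. The second fundamental form then identifies the successor with $G(e)\otimes L$, for some $e\in V/tV$. In this situation we say that $G$ \textit{has successor} $e$.

\begin{lemma}\label{lem-steer}
\leavevmode
\begin{enumerate}
\item Let $E_k$ be as in (M4). For every $e\in V$, there is a lifting $G$ of $E_k$ to $Z_1$ with trivial determinant such that $(G,0)$ has successor $e$.
\item Let $a\in H^1(Z_k,\cT)$ define a nilpotent ordinary indigenous bundle. There are a lifting $b\in V$ of $a$ and a Frobenius-semilinear bijection $P\colon V\to V$ such that, with
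\[
\Psi(e)=b+t^{1/p}P^{-1}(e),
\]
the Higgs bundle $G(\Psi(e))$ has successor $e$ for every $e\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat both parts together. In (1), a \textit{lifting} is a bundle $G$ on $Z_1$ with trivial determinant which lifts $E_k$, and we put $\cS=\End^0G$. In (2), a lifting is a Higgs bundle $G=G(e)$ with $e\equiv a$ modulo $\mm$, and we put $\cS=\cT\subset\End G$. In both cases $\cS$ commutes with $\theta$, so $F^*\cS$ acts on $H=\Car(G)$.

Let $G$ be a lifting and $0<c\le1$. Suppose that $L$ lifts to a subbundle of $H/t^c$. The local liftings of this subbundle to $H/t^{2c}$ form a torsor under $\Hom(L,Q)=\cT$. Let $o_c(G)\in H^1(Z_c,\cT)$ be its class. For $c=1$, these liftings correspond to the local splittings of $\Fil/t\Fil\to L$. So $o_1(G)$ is the successor of $G$.

Let $u\in H^1(Z_{c/p},\cS)$. Reglue $G/t^{2c/p}$ by $1+t^{c/p}u$, and extend the result to a lifting $G_u$. The bundle $H/t^{2c}$ depends only on $G/t^{2c/p}$, and it is reglued by $1+t^cF^*u$. The connection on $H/t^c$ and its subbundle do not change. Therefore
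\[
o_c(G_u)=o_c(G)+P_c(u),
\]
where $P_c$ is, up to a sign, the composite
\[
H^1(Z_{c/p},\cS)\xrightarrow{F^*}H^1(Z_c,F^*\cS)\to H^1(Z_c,\cT).
\]
This is a map between free modules of rank $3g-3$. It is semilinear for the isomorphism $\oo^\flat/t^{c/p}\to\oo^\flat/t^c$, and it is bijective modulo $\mm$ by (M4) or (M2). Hence $P_c$ is bijective, and we can prescribe $o_c(G_u)$ arbitrarily.

Start with any lifting. By finite presentation, $L$ lifts modulo $t^c$ for some $c=2^{-m}$. We prescribe the value $0$ for $c,2c,\dots,\frac12$ in turn, and arrive at a lifting for which $L$ lifts modulo $t$. Prescribing $o_1=e$ proves (1). For (2), choose $b$ with $o_1(G(b))=0$, and lift the map $P_1\colon V/t^{1/p}\to V/t$ of $G(b)$ to a semilinear bijection $P$ of $V$.
\end{proof}

Choose two nilpotent ordinary indigenous bundles on $Z_k$. Let $D,D'$ be their Hasse divisors and $\Psi,\Psi'$ the maps of Lemma~\ref{lem-steer}(2). By (M3), the divisors are reduced and distinct. As they have the same degree, there is a point $x_0\in D\setminus D'$. For $n\ge2$, put $\Psi_n=\Psi$ if $n\in A$ and $\Psi_n=\Psi'$ otherwise. We claim that there are $e_1,e_2,\ldots\in V$ with
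\begin{equation}\label{eq-orbit}
e_{n-1}=\Psi_n(e_n)\qquad\text{for all }n\ge2 .
\end{equation}

Since the $\Psi_n$ are injective, it suffices to find a point $e_1$ in all the nested sets $\Psi_2\cdots\Psi_n(V)$. The $n$-th set is a coset of $t^{r_n}V$, where $r_n=p^{-1}+\dots+p^{-(n-1)}<1$. Through $V/tV\cong(\oo/p)^{3g-3}$, these cosets correspond to nested balls in $\oo^{3g-3}$. If $C$ is spherically complete, they have a common point.

If $A$ is eventually periodic, it suffices to find a fixed point of the composite of the $\Psi_n$ over one period, of length $r$ say. In coordinates, the fixed point equation has the form $(e_{(i)}^{p^r})_i=\Phi e+v$, where $e_{(i)}$ are the coordinates of $e$, and the matrix $\Phi$ and the vector $v$ have entries in $\oo^\flat$. These equations define a non-zero finite free $\oo^\flat$-algebra. They have a solution because $C^\flat$ is algebraically closed. This proves the claim.

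By Lemma~\ref{lem-steer}(1), there is a lifting $G_0$ of $E_k$ with zero Higgs field and successor $e_1$. By \eqref{eq-orbit}, it begins an unstable flow with $\ell=g-1$, in which $G_n$ is a twist of $G(e_n)$ for $n\geq1$. We have $D_n=D$ for $n\in A$ and $D_n=D'$ otherwise. So the coefficient of $x_0$ in $\Delta$ is
\[
\sum_{n\in A}p^{-n}.
\]
This number is rational exactly when $A$ is eventually periodic.

Lift $G_0$ to a bundle $\cE$ on $\cZ$ with trivial determinant, and let $E_A$ be its generic fibre. It is stable because $E_k$ is. The bundle $\cE$ realises the flow along the identity, with $N=\Oh$. Hence (1) and (2) follow from Theorem~\ref{thm-obs}. For the last assertion, take $C=\C_p$. As $\oo/p=\overline{\Z}_p/p$, the bundle $G_0$ is defined over the integers of a finite extension of $\Q_p$ modulo $p$, and we lift it over that extension. \qed

\subsection{Proof of Theorem~\ref{thm-all}}
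Theorem~\ref{thm-obs} only requires a map modulo $p^2$. The next lemma provides such maps on \'etale covers of an arbitrary curve.

\begin{lemma}\label{lem-approx}
Let $X$ and $Z'$ be curves over $\overline{\Q}_p$, with $X$ of genus at least two, and let $\cZ'$ be a model of $Z'_{\C_p}$. There are a connected finite \'etale cover $Y\to X_{\C_p}$, a model $\cY$ of $Y$, and a morphism $\cY/p^2\to\cZ'/p^2$ which is non-constant on the special fibre.
\end{lemma}

\begin{proof}
Choose a simply branched map $Z'\to\PP^1$ and a finite map $X\to\PP^1$. Let $X'$ be a component of the normalised fibre product. All ramification indices of $X'\to X$ are at most $2$.

We work with Berkovich spaces over $\C_p$. Around each branch point $x$, choose an open disc $\mathbb D_x$ with a coordinate $T$ centred at $x$. We take these discs disjoint and so small that the following holds. The preimage of $\mathbb D_x$ in $X'$ is a disjoint union of discs $\mathbb B$, each with a coordinate $w$ such that $T=w$ or $T=w^2$. Moreover, all points of $\mathbb B$ have the same image in $\cZ'$ modulo $p^2$. Let $\zeta_x\in\mathbb D_x$ be a point $|T|=r$ with $r\notin|\C_p^\times|$.

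We first find a finite \'etale cover $X_2\to X$ on which $T$ is a square near all points above $\zeta_x$, for every $x$. This property passes to further covers, so we may treat one $x$ at a time. By \cite[Theorem A]{MT}, every open disc in $X^{\mathrm{an}}$ contains the image of a point of positive genus on some finite \'etale cover. Hence there is a Galois \'etale cover $X_1\to X$ with points of positive genus above both components of $X^{\mathrm{an}}\setminus\{\zeta_x\}$. These points lie on the skeleton of the stable model of $X_1$, which is connected and Galois invariant. So all points above $\zeta_x$ lie on edges of this skeleton.

The curve $X_1$ has a Galois \'etale cover $X_2$ with even ramification index along every edge. Indeed, the maximal abelian \'etale cover of exponent $2$ of the stable reduction has no separating nodes. Each cycle in its dual graph is the branch locus of an admissible double cover, and these covers lift to characteristic zero because $p$ is odd. At a point of $X_2$ above $\zeta_x$, the value $|T|$ is now a square in the value group, and the residue field of the valuation is $\overline{\F}_p$. By Hensel's lemma, $T$ is a square near that point.

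Since $X_2\to X$ is finite, $T$ is a square on the preimage of an annulus $r_1\le|T|\le r_2$ around each $\zeta_x$, with $r_1,r_2\in|\C_p^\times|$. Let $Y^{\mathrm{ext}}$ be the part of $X_2\times_XX'$ over the complement of the discs $|T|<r_1$. Let $Y^{\mathrm{int}}$ be the disjoint union, over all $x$ and all $\mathbb B$ above $\mathbb D_x$, of $\deg(\mathbb B/\mathbb D_x)$ copies of the preimage of $\{|T|\le r_2\}$ in $X_2$. Over the annuli, the square roots of $T$ identify these two spaces. Gluing them gives a finite \'etale cover $Y\to X_2$, which is algebraic by GAGA.

We map $Y^{\mathrm{ext}}$ to $Z'$ through $X'$. We map the part of $Y^{\mathrm{int}}$ indexed by $\mathbb B$ to the image in $Z'$ of the centre of $\mathbb B$. By Raynaud's theory of formal models, $Y$ has a semistable model $\cY$ whose completion has open subschemes with generic fibres $Y^{\mathrm{ext}}$ and $Y^{\mathrm{int}}$, on which both maps extend to maps to $\cZ'$. On the overlap, the two pullbacks of a local function on $\cZ'$ differ by a function of supremum norm at most $|p|^2$. As $\cY$ has reduced special fibre, this difference is divisible by $p^2$. So the maps glue to $\cY/p^2\to\cZ'/p^2$.

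Each disc $\mathbb B$ specialises to a closed point of $\cZ'$. Hence the image contains the generic points of the special fibre of $\cZ'$. We finish by passing to a suitable connected component of $Y$.
\end{proof}

If $k$ is not algebraic over $\F_p$, we take the flow of Lemma~\ref{lem-line} for some $z\in\oo$ with transcendental residue. We let $\cZ'\to\cZ=\PP^1$ be the finite cover of Subsection~\ref{sec-pencil}.

If $C$ is spherically complete, we take a smooth curve $\cZ$ over $\overline{\Z}_p$ with special fibre in $\mathcal U_2$, and we choose its lifting and charts over $\C_p$. Over $C$, we take the flow of Subsection~\ref{sec-digits} for a set $A$ which is not eventually periodic. We let $\cZ'\to\cZ$ be a finite cover over $\overline{\Z}_p$ on which liftings of the coordinates $T_i$ have $p$-th roots.

In both cases $\Delta$ is not rational. Apply Lemma~\ref{lem-approx} to $X$ and $\cZ'$, and extend scalars to $C$. We obtain a finite \'etale cover $f\colon Y\to X_C$ and an adapted map
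\[
q\colon\cY/p^2\to\cZ'/p^2\to\cZ/p^2 ,
\]
whose roots $u_i$ are pulled back from $\cZ'$. The bundle $q^\circ G_0\otimes N$ is defined on $\cY/p$. In the first case this follows from \eqref{eq-cocycle}, with $N$ the pullback of $\Oh(-p)$. In the second case $\theta=0$ and $N=\Oh$. Lift this bundle to $\cY$. The lift realises the flow, so its generic fibre $E$ is semistable of degree zero by Corollary~\ref{cor-obs}.

Since $f$ is \'etale, $f_*E$ is also semistable of degree zero. Let $M\subset f_*E$ be a stable subbundle of degree zero. By adjunction there is a non-zero map $f^*M\to E$. By Theorem~\ref{thm-obs}(1), the bundle $f^*M$ has no potentially strongly semistable reduction and does not come from a representation. Both properties are preserved by pullback, so $M$ has neither of them. \qed

\subsection{Consequences for syzygy bundles}
By a lemma of Brenner recorded in \cite[Lemma 2.4]{Hahn}, every vector bundle on a curve is a twist of a syzygy bundle by a line bundle. The counterexamples above are therefore twists of semistable syzygy bundles. They have no strongly semistable extension to any Mustafin model, whatever finite cover, projective embedding and lattice configuration one chooses. Over $\overline{\Q}_p$, Corollary~\ref{cor-degree} shows that no single finite cover of a curve with good reduction in $\mathcal U_g$ carries such models for all stable bundles of rank two with trivial determinant.

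\begin{thebibliography}{Moc99}

\bibitem[And]{And} F.~Andreatta, \emph{On a $p$-adic version of Narasimhan and Seshadri's theorem}, preprint, 2024.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. 270 (1985).

\bibitem[Bre]{Bre} H.~Brenner, \emph{On a problem of Miyaoka}, in: Number fields and function fields, Progr. Math. 239 (2005).

\bibitem[DW05]{DW05} C.~Deninger and A.~Werner, \emph{Vector bundles on $p$-adic curves and parallel transport}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[DW10]{DW10} C.~Deninger and A.~Werner, \emph{Vector bundles on $p$-adic curves and parallel transport II}, Adv. Stud. Pure Math. 58 (2010).

\bibitem[Fal89]{Fal89} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

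\bibitem[Fal05]{Fal05} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem[FK]{FK} K.~Fujiwara and F.~Kato, \emph{Foundations of rigid geometry I}, EMS, 2018.

\bibitem[Hah]{Hahn} M.~A.~Hahn, \emph{Mustafin models of projective varieties and vector bundles}, arXiv preprint, 2020.

\bibitem[HW]{HW} M.~A.~Hahn and A.~Werner, \emph{Strongly semistable reduction of syzygy bundles on plane curves}, arXiv preprint, 2019.

\bibitem[Heu24]{Heu24} B.~Heuer, \emph{A geometric $p$-adic Simpson correspondence in rank one}, Compos. Math. 160 (2024).

\bibitem[Heu25]{Heu25} B.~Heuer, \emph{A $p$-adic Simpson correspondence for smooth proper rigid varieties}, Invent. Math. 240 (2025).

\bibitem[HX]{HX} B.~Heuer and D.~Xu, \emph{$p$-adic non-abelian Hodge theory for curves via moduli stacks}, preprint, 2024.

\bibitem[LSZ15]{LSZ15} G.~Lan, M.~Sheng and K.~Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. 22 (2015).

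\bibitem[LSZ19]{LSZ19} G.~Lan, M.~Sheng and K.~Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Lan]{Lan} S.~G.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[LSW]{LSW} X.~Lin, M.~Sheng and J.~Wang, \emph{A torsion property of the zero of Kodaira--Spencer over $\PP^1$ removing four points}, arXiv:2212.02038.

\bibitem[Moc96]{Moc96} S.~Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. RIMS 32 (1996), 957--1151.

\bibitem[Moc99]{Moc99} S.~Mochizuki, \emph{Foundations of $p$-adic Teichm\"uller theory}, AMS/IP Stud. Adv. Math. 11, 1999.

\bibitem[MT]{MT} S.~Mochizuki and S.~Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint, version of March 2024.

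\bibitem[OV]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

\bibitem[OAI]{OAI} OpenAI, \emph{\'Etale covers with a prescribed exterior sheet}, preprint, September 2026.

\bibitem[SYZ]{SYZ} R.~Sun, J.~Yang and K.~Zuo, \emph{Projective crystalline representations of \'etale fundamental groups and twisted periodic Higgs--de Rham flow}, arXiv:1709.01485.

\bibitem[Wak]{Wak} Y.~Wakabayashi, \emph{An explicit formula for the generic number of dormant indigenous bundles}, Publ. RIMS 50 (2014), 383--409.

\bibitem[Xu17]{Xu17} D.~Xu, \emph{Transport parall\`ele et correspondance de Simpson $p$-adique}, Forum Math. Sigma 5 (2017).

\bibitem[Xu22]{Xu22} D.~Xu, \emph{Parallel transport for Higgs bundles over $p$-adic curves}, preprint, 2022.

\bibitem[XZ]{XZ} D.~Xu and X.~Zhu, \emph{$p$-adic representations for rank-two nilpotent Higgs bundles}, arXiv:2611.39643.

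\end{thebibliography}

\end{document}
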